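\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\e}{\mathrm e}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\Nc}{\mathcal N}
\title{Kloosterman sums to prime moduli along a short family}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Let $S(m,n;c)$ be the Kloosterman sum. Katz's horizontal Sato--Tate
conjecture predicts cancellation in the sum of $S(h,h;p)/\sqrt p$ over
primes. We prove this unconditionally for almost all $h$ in a range much
shorter than the primes. For fixed $\varepsilon>0$ and
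$X^{1/15+\varepsilon}\le H\le X^{1/2-\varepsilon}$ we have
\[
\sum_{h\le H}\Bigl|\sum_{p\le X}\frac{S(h,h;p)}{\sqrt p}\Bigr|=o(H\pi(X)).
\]
Kuznetsov's formula reduces the problem to moduli with three factors.
We write the resulting sums as bilinear forms on a graph of lattice vectors,
and remove the local factors that cannot be estimated by passing to closed walks.
\end{abstract}

\section{Introduction and main result}\label{sec:intro}
For integers $m,n$ and $c\ge1$ put
\[
S(m,n;c)=\sum_{\substack{x\bmod c\\(x,c)=1}}\e\Bigl(\frac{mx+n\bar x}{c}\Bigr),
\]
where $\e(t)=\exp(2\pi it)$ and $x\bar x\equiv1\bmod c$. Weil's bound places
$S(m,n;p)/\sqrt p$ in $[-2,2]$ for primes $p\nmid mn$. Katz \cite{Katz80}
conjectured that, for fixed nonzero $m,n$, these numbers follow the
Sato--Tate law as $p$ varies. The first moment of the conjecture is
\begin{equation}\label{eq:katz}
\sum_{p\le X}\frac{S(m,n;p)}{\sqrt p}=o(\pi(X)),
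\end{equation}
and this is not known for any pair $(m,n)$.

Kuznetsov \cite{Kuz} obtained cancellation when the modulus runs over all
integers. Fouvry and Michel \cite{FM} combined spectral estimates with a
sieve to find sign changes at almost prime moduli; see also
Matom\"aki \cite{Mat} and Xi \cite{Xi}. Drappeau and Maynard \cite{DM}
deduce cancellation over primes from the existence of exceptional
characters. For the analogous Sali\'e sums the problem was solved by Duke,
Friedlander and Iwaniec \cite{DFI95}. When the parameters vary, Katz
\cite{Katz88} proved the Sato--Tate law for a single large prime, and
Shparlinski \cite{Shp} obtained the horizontal law on average over boxes
containing more than $X$ pairs $(m,n)$.

We prove \eqref{eq:katz} for almost all members of a much smaller family,
namely $m=n=h$ with $h\le H$. Taking the mean square and completing the
sum over $h$ does this for $H\ge X^{1+\varepsilon}$.

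\begin{theorem}\label{th:main}
Fix $\varepsilon>0$. As $X\to\infty$, uniformly for
$X^{1/15+\varepsilon}\le H\le X^{1/2-\varepsilon}$,
\begin{equation}\label{eq:main}
\sum_{h\le H}\Bigl|\sum_{p\le X}\frac{S(h,h;p)}{\sqrt p}\Bigr|=o(H\pi(X)).
\end{equation}
In particular, the inner sum is $o(\pi(X))$ for all but $o(H)$ of the
positive integers $h\le H$.
\end{theorem}

We know of no earlier unconditional result with so short an average.
The theorem does not decide \eqref{eq:katz} for any fixed $h$, and the
method does not reach $H=X^\varepsilon$. The limiting case is a modulus
with three prime factors of sizes $X^{6/15}$, $X^{5/15}$ and $X^{4/15}$.

The main step is Proposition~\ref{prop:three}, which saves a power of $X$
in sums over moduli with three factors. Its proof uses the passage to a
complementary divisor from Duke, Friedlander and Iwaniec \cite{DFI97},
and a stratification theorem of Fouvry, Kowalski, Michel and Sawin
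\cite{FKMS} based on an idea of Xu \cite{Xu}. The argument with closed
walks is related to the spectral refutation of systems of parity
constraints, and we normalize degrees as Hsieh, Kothari and Mohanty
\cite{HKM} do.

\section{Arithmetic preliminaries and complete sums}\label{sec:complete}
We write $x\sim M$ for $M<x\le2M$, and $\tau$ for the divisor function.
Put
\[
V_c(z)=c^{-1/2}S(z,z;c)\quad\text{if $c$ is squarefree and $(z,c)=1$},
\]
and $V_c(z)=0$ otherwise. This function is real and even in $z$. It
satisfies $|V_c(z)|\le\tau(c)$ and
\begin{equation}\label{eq:twist}
V_{cd}(z)=V_c(z\bar d)V_d(z\bar c)\qquad((c,d)=1).
\end{equation}
Call an integer $\delta$-rough if it has no prime factor up to $X^\delta$.
For $\delta$-rough $c\le X^{O(1)}$ we have $V_c(z)\ll_\delta1$.
In Sections~\ref{sec:walks}--\ref{sec:three} the number $0<\delta<1$ is
fixed, implied constants may depend on it, and $X$ is sufficiently large.

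A vector in $\Z^2$ is primitive if its coordinates are coprime.
If $\Lambda\subset\Z^2$ is a lattice of index $D$, then
\begin{equation}\label{eq:primitive}
\#\{v\in\Lambda:\ v\text{ primitive},\ |v_1|\le R_1,\ |v_2|\le R_2\}
\ll1+R_1R_2/D.
\end{equation}
To see this, order the vectors in each quadrant by argument. Consecutive
ones span triangles with disjoint interiors, each of area at least $D/2$.

We quote two results over finite fields. Let $\F$ have odd characteristic
$p$ and $Q$ elements, and put
$\Kl(a)=Q^{-1/2}\sum_{x\in\F^*}\e(\operatorname{Tr}(x+a/x)/p)$.
Thus $V_p(z)=\Kl(z^2)$ for $z\in\F_p^*$. If $a_1,\dots,a_m\in\F^*$ and some
value occurs among them an odd number of times, then
\begin{equation}\label{eq:products}
\sum_{s\in\F^*}\prod_{i=1}^m\Kl(a_is^2)\ll_m Q^{1/2}.
\end{equation}
This follows from Deligne's theorem, because distinct dilates of the
Kloosterman sheaf have a product of copies of $\mathrm{SL}_2$ as their
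joint geometric monodromy group; see \cite[Ch.~11]{Katz88},
\cite[\S1.8]{Katz90} and \cite{FKM}. The group is connected, so it is
unchanged by the substitution $s\mapsto s^2$.

The second result is the stratification theorem of \cite[\S2]{FKMS}.
Let $\mathcal F$ be a bounded constructible $\ell$-adic complex on
$\mathbb G_m^n$ over $\F_p$, mixed with integral weights, of complexity
at most $C$ in the sense of \cite{QST}. Suppose that for an integer $r\ge1$ its trace
functions satisfy
$\sum_{\mathbf s\in(\F^*)^n}|t_{\mathcal F}(\mathbf s)|^{2r}\ll Q^a$
over all finite extensions $\F$ of $\F_p$. Then for each integer $w$ there is a
closed subvariety $\mathcal Z$, of total degree $O_{n,C}(1)$, such that
\begin{equation}\label{eq:strata}
\dim\mathcal Z\le a-r(w+1),\qquad
t_{\mathcal F}(\mathbf s)\ll_{n,C}p^{w/2}\quad
(\mathbf s\in(\F_p^*)^n\setminus\mathcal Z).
\end{equation}

\begin{lemma}\label{lem:complete}
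Let $p$ be an odd prime and $m\ge2$. Let $g_1,\dots,g_m\in\F_p[\rho]$ be
nonzero, pairwise nonproportional polynomials of degree at most two.
Let $e_1,\dots,e_m$ be positive integers with $e_1,e_2$ odd, and put
\[
F(\rho,\xi)=\prod_{i=1}^mV_p\bigl(\xi/g_i(\rho)\bigr)^{e_i},
\]
with value zero if some $g_i(\rho)=0$. For an integer $r\ge1$ and $S\ge1$,
\[
\sum_{\rho,\xi\in\F_p}\prod_{j=1}^{4r}F(\rho,s_j\xi)\ll p
\]
for all but $O(S^{4r}(S^{-1}+p^{-1})^r)$ of the integer tuples with
$s_j\sim S$. The constants depend only on $r$ and $\sum e_i$.
\end{lemma}
\begin{proof}
The sum vanishes if $p$ divides some $s_j$. Let $U$ be the open subset of
the line on which the $g_i(\rho)^2$ are nonzero and distinct. Its complement has
$O(1)$ points, which contribute $O(p)$. Let $\Sigma(\mathbf s)$ be the sum
over $(\rho,\xi)\in U\times\mathbb G_m$, and define it over every finite
extension $\F$ by using $\Kl(z^2)$ for $V_p(z)$. By the trace formula,
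$\Sigma$ is the trace function of the direct image with compact supports
of a tensor product of pullbacks of the Kloosterman sheaf. This complex is
mixed with integral weights, and has bounded complexity by \cite{QST}.

Since $F$ is real,
\[
\sum_{\mathbf s\in(\F^*)^{4r}}|\Sigma(\mathbf s)|^{2r}
=\sum_{(\rho_1,\xi_1),\dots,(\rho_{2r},\xi_{2r})}
\Bigl(\sum_{s\in\F^*}\prod_{a=1}^{2r}F(\rho_a,s\xi_a)\Bigr)^{4r}.
\]
Put $z_{a,i}=(\xi_a/g_i(\rho_a))^2$. For each $a$ these $m$ values are
distinct. By \eqref{eq:products}, the inner sum is $O(Q^{1/2})$ unless each
of the $4r$ values $z_{a,1},z_{a,2}$ equals some $z_{a',i}$ with $a'\ne a$.

Fix one of the $O(1)$ patterns of such equations. At least $2r$ of them
have $a'<a$, or at least $2r$ have $a'>a$. Choose the points
$(\rho_a,\xi_a)$ in increasing or decreasing order accordingly. The map
$(\rho_a,\xi_a)\mapsto(z_{a,1},z_{a,2})$ has bounded fibres, because
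$g_1/g_2$ is nonconstant. Each equation involving an earlier point
therefore saves a factor $Q$, and there are $O(Q^{2r})$ exceptional tuples.

The moment is thus $O(Q^{2r}Q^{4r}+Q^{4r}Q^{2r})=O(Q^{6r})$.
By \eqref{eq:strata} with $w=2$, we have $\Sigma(\mathbf s)\ll p$ outside
a variety of dimension at most $3r$ and bounded degree. Such a variety
meets a product of $4r$ sets of size at most $Y$ in $O(Y^{3r})$ points.
To finish, split the range of each $s_j$ into $O(1+S/p)$ intervals with
at most $\min(p,2S)$ integers.
\end{proof}

\section{Closed walks on a graph of lattice vectors}\label{sec:walks}
Let $1<q\le X$ be squarefree and $\delta$-rough, let $S\ge X^\delta$,
and let $1\le R,R'\le X^2$. Consider the bipartite graph whose left and
right vertices are the primitive vectors $v\in[-R,R]^2$ and
$v'\in[-R',R']^2$, and whose edges are the pairs with $\det(v,v')$
coprime to $q$. Give the edges weights $w(v,v')\ge0$ such that, for some $W>0$,
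\begin{equation}\label{eq:spread}
\sum_{v,v'}w(v,v')\le W,\qquad
\|w\|_\infty\Bigl(R^2+R'^2+\frac{R^2R'^2}{p}\Bigr)\le WX^{-\delta}
\quad(p\mid q).
\end{equation}
For each $s\sim S$ let $w_s$ be a complex weight with $|w_s|\le w$.
For $\rho,\xi\bmod q$ put
\[
\sigma_{\rho,\xi}(v,v')=
V_q\bigl(\xi\det(v,v')\,\overline{(v_1+\rho v_2)(v_1'+\rho v_2')}\bigr),
\]
with value zero when the inverse does not exist. Define
\[
\Nc(\rho,\xi)=\frac1{SW}\sum_{s\sim S}\ \max_{|f|,|f'|\le1}
\Bigl|\sum_{v,v'}w_s(v,v')f(v)f'(v')\sigma_{\rho,s\xi}(v,v')\Bigr|.
\]

\begin{lemma}\label{lem:walks}
There is an integer $r\ge4$, depending only on $\delta$, such that
\[
\sum_{\rho,\xi\bmod q}\Nc(\rho,\xi)^r\ll q.
\]
\end{lemma}
\begin{proof}
On the two sides of the graph put
\[
d(v)=\frac W{R^2}+\sum_{v'}w(v,v'),\qquad
d(v')=\frac W{R'^2}+\sum_vw(v,v').
\]
The sum of $d$ over all vertices is $O(W)$. Give a step from a vertex $a$
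along an edge of weight $w$ the mass $w/d(a)$. The steps from $a$ have total
mass at most one. For $p\mid q$, call the image of a vertex in
$\mathbb P^1(\F_p)$ its direction. By \eqref{eq:primitive} and
\eqref{eq:spread}, the steps from $a$ that end in a prescribed direction
have total mass $O(X^{-\delta})$.

Let $L=\lceil9/\delta\rceil$. For a walk $\Gamma$ of $2L$ steps from a left
vertex $a$, let $\nu(\Gamma)$ be $d(a)/W$ times the product of the masses
of its steps. Then $\sum_\Gamma\nu(\Gamma)\ll1$. Let $\nu(a,b)$ be the
sum of $\nu(\Gamma)$ over the walks from $a$ to $b$.

Fix $s,\rho,\xi$. Let $\Nc_s$ be the maximum in the definition of $\Nc$,
divided by $W$, and let $f,f'$ attain it. Let $\mathbf A$ be the matrix
with entries $w_s(v,v')\sigma_{\rho,s\xi}(v,v')/\sqrt{d(v)d(v')}$, and put
$\phi(v)=\overline{f(v)}\sqrt{d(v)/W}$. Cauchy--Schwarz gives
$\Nc_s^2\ll\langle\mathbf{AA}^*\phi,\phi\rangle$. As $\mathbf{AA}^*$ is
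positive semidefinite and $\|\phi\|_2\ll1$, the spectral theorem and
H\"older's inequality give
\[
\Nc_s^{2L}\ll\langle(\mathbf{AA}^*)^L\phi,\phi\rangle
\le\sum_{a,b}\Bigl|\sum_{\Gamma:a\to b}
\nu(\Gamma)c_s(\Gamma)\sigma_{\rho,s\xi}(\Gamma)\Bigr|.
\]
Here $\sigma(\Gamma)$ is the product of $\sigma$ along the walk, and
$|c_s(\Gamma)|\le1$ does not depend on $\rho,\xi$.
For a pair $C=(\Gamma,\Gamma')$ of walks from $a$ to $b$, where $\nu(a,b)>0$, put
$\nu(C)=\nu(\Gamma)\nu(\Gamma')/\nu(a,b)$. We regard $C$ as a closed walk.
Then $\sum_C\nu(C)\ll1$, and Cauchy--Schwarz in $(a,b)$ gives
\begin{equation}\label{eq:cycles}
\Nc_s^{4L}\ll\sum_C\nu(C)c_s(C)\sigma_{\rho,s\xi}(C),\qquad |c_s(C)|\le1.
\end{equation}
The functions $f,f'$ no longer appear.

Each step of $C$ joins two distinct directions modulo $p$. Call $C$ even
at $p$ if every unordered pair of directions is joined an even number
of times. Fix $\Gamma$, and call a step of $\Gamma'$ fresh if it ends in a
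direction that occurs neither in $\Gamma$ nor earlier in $\Gamma'$.
If $C$ is even, the pair joined by a fresh step is joined again by a later
step, which is not fresh. Distinct fresh steps join distinct pairs.
Hence at least $L$ steps of $\Gamma'$ end in one of $O(1)$ directions
already known, and these $\Gamma'$ have total mass $O(X^{-\delta L})$.
There are $O(R^4)$ pairs $(a,b)$, so
\begin{equation}\label{eq:even}
\sum_{C\text{ even at some }p\mid q}\nu(C)\ll R^4X^{-\delta L}\le X^{-1}.
\end{equation}

Put $r_0=\lceil1/\delta\rceil$ and $r=16Lr_0$. Average \eqref{eq:cycles}
over $s$, raise to the power $4r_0$, and use H\"older's inequality in $s$
and in $C$. After expanding the power we obtain
\[
\sum_{\rho,\xi}\Nc(\rho,\xi)^r\ll\sum_C\frac{\nu(C)}{S^{4r_0}}
\sum_{s_1,\dots,s_{4r_0}\sim S}
\Bigl|\sum_{\rho,\xi\bmod q}\prod_j\sigma_{\rho,s_j\xi}(C)\Bigr|.
\]
The complete sum is always $O(q^2)$, and it factors over the primes
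$p\mid q$ by \eqref{eq:twist}. Modulo $p$, the polynomial
$(v_1+\rho v_2)(v_1'+\rho v_2')/\det(v,v')$ is determined up to sign by the
unordered pair of directions. Different pairs give nonproportional
polynomials. Suppose $C$ is not even at $p$. Then at least two pairs are joined
an odd number of times, since a closed walk has even degree at every
direction. After a dilation of $\xi$, Lemma~\ref{lem:complete} therefore applies to the
factor at $p$.

Thus, if $C$ is even at no $p\mid q$, the complete sum is $O(q)$ except for
a proportion $O(X^{-\delta r_0})=O(X^{-1})$ of the tuples. With
\eqref{eq:even} the total is $O(q+q^2/X)=O(q)$.
\end{proof}

\section{Bilinear sums with a fixed factor of the modulus}\label{sec:bilinear}
Keep $q$ and $S$ as in Section~\ref{sec:walks}. Let $T\ge1$,
$1\le M\le M'\le KM$ and $K,M'\le X$, and put $A=(MM'/K)^{1/2}$.
Let $w(k,u)\ge0$ be defined for $|k|\sim K$, $(k,q)=1$ and
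$u\in(\Z/k\Z)^*$. Assume that for some $\Delta>0$,
\begin{gather}
\sum_{k,u}w(k,u)\le\Delta K,\label{eq:w1}\\
\sum_{k,u:\ un\equiv n'\bmod k}w(k,u)\le\Delta\gcd(n,n')
\qquad(0<|n|\le M/A,\ \ 0<|n'|\le M'/A),\label{eq:w2}\\
\|w\|_\infty\,(M'/M+K/p)\le\Delta X^{-\delta}\qquad(p\mid q).\label{eq:w3}
\end{gather}
Let $|w_{s,t}|\le w$, and let $\beta,\beta'$ be bounded by one and
supported on $\delta$-rough integers. Put
\[
\mathcal B(s,t)=\sum_{|k|\sim K}\ \sum_{x\sim M,\ x'\sim M'}
w_{s,t}(k,x'\bar x)\beta_x\beta'_{x'}V_{qxx'}(kst).
\]
Only terms with $k,q,x,x'$ pairwise coprime contribute.

\begin{lemma}\label{lem:bilinear}
Suppose that either
\begin{itemize}
\item[(i)] $A^2\ge qX^\delta$, or
\item[(ii)] $w_{s,t}$ does not depend on $t$, and
$\min(A^2,T,A^2T/q)\ge X^\delta$.
\end{itemize}
Then, with $c=c(\delta)>0$,
\[
\sum_{s\sim S}\sum_{t\sim T}|\mathcal B(s,t)|\ll ST\Delta MM'X^{-c}.
\]
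\end{lemma}
\begin{proof}
Let $r$ be given by Lemma~\ref{lem:walks} for $\delta/2$, and put
$Z=X^{\delta/(4r)}$. In both cases $A\ge X^{\delta/2}$.
For given $(k,u)$ the pair $(x,x')$ is a primitive vector in the lattice
\[
\Lambda_{k,u}=\{(n,n'):n'\equiv un\bmod k\},
\]
of index $|k|$. By \eqref{eq:primitive} there are $O(A^2)$ such pairs.

Use the norm $\max(|n|/M,|n'|/M')$. A nonzero vector of $\Lambda_{k,u}$
with norm at most $1/(AZ)$ has $nn'\ne0$, since $M'/A\le K<|k|$.
By \eqref{eq:w2}, the pairs $(k,u)$ admitting such a vector have total
weight $O(\Delta KZ^{-2}\log X)$. They contribute
$O(\Delta MM'Z^{-2}\log X)$ to $\mathcal B(s,t)$.

By Minkowski's second theorem, each remaining lattice has a basis
$(v_1,v_1'),(v_2,v_2')$ of vectors of norm $O(Z/A)$. Put $v=(v_1,v_2)$ and
$v'=(v_1',v_2')$, and order the basis so that $\det(v,v')=k$. Both vectors
are primitive, since $\Lambda_{k,u}$ projects onto each coordinate.
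The pair $(v,v')$ determines $(k,u)$. We make it an edge of weight $w(k,u)$
in the graph of Section~\ref{sec:walks}, with
\[
R\asymp ZM/A,\qquad R'\asymp ZM'/A,\qquad W=\Delta K.
\]
Since $Z^4\le X^{\delta/4}$, conditions \eqref{eq:w1} and \eqref{eq:w3} give
\eqref{eq:spread} with $\delta/2$.

The points of $\Lambda_{k,u}$ are $(x,x')=(\ell\cdot v,\ell\cdot v')$ with
$\ell\in\Z^2$. For the points in our sum, $\ell$ is primitive and
$|\ell|\ll AZ$ by Cramer's rule. Take the sum over $\ell$ outside the
sum over edges, and write
\[
V_{qxx'}(kst)=V_q(kst\,\overline{xx'})\,V_x(kst\,\overline{qx'})\,
V_{x'}(kst\,\overline{qx}).
\]
For any three vectors $v,v',v''$ we have
\[
\det(v,v')\,\ell\cdot v''\equiv\det(v,v'')\,\ell\cdot v'\pmod{\ell\cdot v}.
\]
Hence $k\overline{x'}\bmod x$ has the same value on all edges at $v$ with
$(x,x')=1$. Likewise $k\bar x\bmod x'$ depends only on $\ell$ and $v'$.
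For fixed $\ell,s,t$, the last two factors can therefore be absorbed into
bounded functions $f(v)$ and $f'(v')$. So can the coefficients, the ranges
of $x,x'$, and the condition $(xx',q)=1$. We take $f$ and $f'$ to vanish at
vertices that occur in no term.

We next drop the condition $(x,x')=1$. As $\ell$ is primitive, $(x,x')$
divides $k$. If it exceeds one and $f(v)\ne0$, then $\ell\cdot v$ is
divisible by one of the $O(1)$ prime factors of $k$ above $X^\delta$.
For each edge this happens for $O(A^2Z^2X^{-\delta/2})$ vectors $\ell$.
The same bound holds for the number of $\ell$ with $(\ell_1,q)>1$, which we
discard. These changes cost $O(\Delta MM'Z^2X^{-\delta/2})$.

For the remaining $\ell$ the factor at $q$ is $\sigma_{\rho,s\xi}(v,v')$,
where $\rho=\ell_2\bar\ell_1$ and $\xi=t\bar\ell_1^{\,2}$. We may assume $(t,q)=1$.
It remains to bound
\begin{equation}\label{eq:parameters}
SW\sum_{t\sim T}\sum_\ell\Nc(\ell_2\bar\ell_1,\,t\bar\ell_1^{\,2}).
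\end{equation}
Suppose that a set of $O(P)$ parameters gives each pair $(\rho,\xi)$ at most $m$
times. By H\"older's inequality and Lemma~\ref{lem:walks}, the sum of $\Nc$
over this set is $O(P(qm/P)^{1/r})$.

In case (i), fix $t$ and take $P=A^2Z^2$. The pair $(\rho,\xi)$
determines $\ell\bmod q$ in $O(1)$ ways. Thus $m\ll1+P/q^2$ and
$qm/P\ll q/P+1/q\ll X^{-\delta}$.
In case (ii) the function $\Nc$ is the same for all $t$, and we take
$P=A^2Z^2T$. By \eqref{eq:primitive},
$m\ll(1+A^2Z^2/q)(1+T/q)$, so that
\[
\frac{qm}P\ll\frac q{A^2T}+\frac1T+\frac1{A^2}+\frac1q\ll X^{-\delta}.
\]
In both cases \eqref{eq:parameters} is $O(ST\Delta MM'Z^2X^{-\delta/r})$.
The lemma follows with $c=\delta/(3r)$.
\end{proof}

\section{Moduli with three factors}\label{sec:three}
Let $BMN\asymp X$, $1\le M\le N$, $X^\delta\le B,J,S\le X$ and
$1\le T\le X$. Let $\alpha,\beta,\gamma$ be bounded by one and supported
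on $\delta$-rough integers. Put
\[
\mathcal T(s,t)=\sum_{j\sim J}\Bigl|\sum_{b\sim B}\sum_{x\sim M}\sum_{y\sim N}
\alpha_b\beta_x\gamma_yV_{bxy}(jst)\Bigr|.
\]

\begin{proposition}\label{prop:three}
With $c=c(\delta)>0$ we have
$\sum_{s\sim S}\sum_{t\sim T}\mathcal T(s,t)\ll JSTX^{1-c}$
in each of the following cases. In \textup{(b)} and \textup{(c)} the
variables $b$ and $j$ are restricted to primes.
\begin{itemize}
\item[(a)] $N/M\le JX^{-\delta}$ and $B^2J\le X^{1-\delta}$.
\item[(b)] $N/M\le BJX^{-\delta}$ and $B^4J\le X^{1-\delta}$.
\item[(c)] $X^\delta\le N/M\le BX^{-\delta}$ and $B^4J\le TX^{1-\delta}$,
together with $J\le B$, $B^2J\le X^{1-\delta}$ and $T\ge X^\delta$.
\end{itemize}
\end{proposition}
\begin{proof}
We use Lemma~\ref{lem:bilinear} with $\delta/2$, and call its exponent
$c_0$. Remove the absolute values in $\mathcal T(s,t)$ by inserting
numbers $a_j$ of modulus one, which may depend on $s,t$.

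In case (a), fix $b$ and take $q=b$, $k=j$, $x'=y$ and $K=J$. Take
$w(k,u)=1$ for positive $k$, and let $\Delta$ be a suitable constant
multiple of $J$. The congruence $un\equiv n'\bmod k$ has at most
$\gcd(n,n')$ solutions $u$. Thus \eqref{eq:w1}--\eqref{eq:w3} hold.
Since $A^2\asymp X/(BJ)$, case (i) of the lemma applies, and we sum over $b$.

In cases (b) and (c) write
$V_{bxy}(jst)=V_y(jst\,\overline{bx})V_{bx}(jst\bar y)$. Let $g\ge0$ be
smooth, compactly supported in $(0,\infty)$, and at least one on $[1,2]$.
In (b), apply Cauchy--Schwarz in $y$ and the class $j\overline{bx}\bmod y$.
In (c), apply it in $j$, $y$ and the class $bx\bmod y$. Put $\Delta_0=J^2$
in (b) and $\Delta_0=J$ in (c). We get
$\mathcal T(s,t)^2\ll J^2N^2\Delta_0^{-1}\mathcal U(s,t)$, where
\[
\mathcal U(s,t)=\sum g(y/N)\,a_j\overline{a_{j'}}\,\alpha_b\overline{\alpha_{b'}}\,
\beta_x\overline{\beta_{x'}}\,V_{bx}(jst\bar y)V_{b'x'}(j'st\bar y).
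\]
The sum is over the solutions of
\begin{equation}\label{eq:switch}
jb'x'-j'bx=ky,\qquad (y,bxb'x')=1,
\end{equation}
with the further conditions $j'=j$ and $j\mid k$ in (c). In that case
$a_j\overline{a_{j'}}=1$. It suffices to save a power of $X$ over
$\Delta_0B^2M^2$ in the average of $\mathcal U(s,t)$.

Put $K_0=JBM/N$ and $\epsilon_0=\min(c_0,\delta)/10$. Then $|k|\ll K_0$.
Once $k,y,j',b,x$ are chosen, \eqref{eq:switch} leaves $X^{o(1)}$ choices for
$j,b',x'$. We have $K_0\ge X^\delta$ in (b) and $K_0/J\ge X^\delta$ in (c).
So the terms with $|k|\le K_0X^{-\epsilon_0}$, including $k=0$,
contribute $O(\Delta_0B^2M^2X^{-\epsilon_0+o(1)})$.

For $k\ne0$, each tuple $(j,j',b,b',x,x')$ gives $X^{o(1)}$ pairs $(k,y)$.
There are $O(\Delta_0B^2M^2X^{-\delta})$ tuples in which two entries have a common
factor, apart from $j=j'$ in (c). We may insert or remove any of them.
For the other tuples $(ky,bxb'x')=1$ holds automatically. By
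\eqref{eq:switch},
\[
j\bar y\equiv k\overline{b'x'}\pmod{bx},\qquad
j'\bar y\equiv-k\overline{bx}\pmod{b'x'}.
\]
Hence \eqref{eq:twist} gives
$V_{bx}(jst\bar y)V_{b'x'}(j'st\bar y)=V_{bb'xx'}(kst)$.

Fix $b\ne b'$, put $q=bb'$, and restrict to $|k|\sim K$, where
$K_0X^{-\epsilon_0}\le K\ll K_0$. Eliminate $y$ by \eqref{eq:switch}.
As a function of $x/M$ and $x'/M$, the factor $g(y/N)$ has derivatives
$O(X^{i\epsilon_0})$ of order $i$. Multiply it by a fixed smooth cutoff and expand in a
Fourier series. The coefficient of index $(n,n')$ is
$O(X^{4\epsilon_0}(1+|n|)^{-2}(1+|n'|)^{-2})$, uniformly in $j,j',k$.
At the cost of a factor $O(X^{4\epsilon_0})$ we are left with sums
$\mathcal B(s,t)$ having $M'=M$ and
\[
w(k,u)=\#\{(j,j'):\ jb'u\equiv j'b\bmod k\}.
\]
Here $j,j'\sim J$ are primes different from $b,b'$, with $j\ne j'$ in (b)
and $j=j'\mid k$ in (c). In (c) the weights $w_{s,t}$ do not depend on $s,t$.

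We check \eqref{eq:w1}--\eqref{eq:w3} with $\Delta=\Delta_0X^{\epsilon_0}$.
Given $j,j',k$, there is at most one $u$ in (b). In (c) there are at most
$j$ values of $u$, and $O(K/j)$ values of $k$. This gives \eqref{eq:w1}.

In \eqref{eq:w2} we have $|n|,|n'|\le\sqrt K$, and the two congruences for
$u$ imply $k\mid jb'n'-j'bn$. This integer is nonzero. Indeed, the reduced
denominator of $j'b/(jb')$ exceeds $JB$ in (b), where $K\ll JB$, and
exceeds $B$ in (c), where $K\ll B^2X^{-\delta}$. Each pair $(j,j')$ therefore allows
$X^{o(1)}$ values of $k$, each with at most $\gcd(n,n')$ values of $u$.

In (b), \eqref{eq:primitive} gives $\|w\|_\infty\ll1+J^2/K$, and
\[
(1+J^2/K)(1+K/B)\ll J+J^2/K+J^2/B\ll\Delta X^{-\delta}.
\]
In (c), $\|w\|_\infty\ll1$ and $1+K/B\ll JX^{-\delta}$. This proves
\eqref{eq:w3} with $\delta/2$.

Finally, $A^2\gg X/(JB^2)$ and $q\asymp B^2$. So case (i) of
Lemma~\ref{lem:bilinear} applies in (b), and case (ii) applies in (c).
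Summing over $b,b'$ and the dyadic $K$, we bound the average of $\mathcal U(s,t)$ by
\[
\Delta_0B^2M^2X^{o(1)}\bigl(X^{-\epsilon_0}+X^{5\epsilon_0-c_0}\bigr).\qedhere
\]
\end{proof}

\section{Moduli with a prescribed divisor}\label{sec:spectral}
Estimates of the following kind are used by Fouvry and Michel \cite{FM}.
We need one that is uniform in $h$.

\begin{lemma}\label{lem:spectral}
Let $g$ be a fixed smooth function with compact support in $(0,\infty)$.
For $1\le h,D\le X^{1/2}$,
\[
\sum_{d\le D}\Bigl|\sum_{n\equiv0\bmod d}\frac{S(h,h;n)}{\sqrt n}\,g(n/X)\Bigr|
\ll X^{3/4+o(1)}(D+h)^{1/2}.
\]
\end{lemma}
\begin{proof}
Take an orthonormal basis of the exceptional Maass cusp forms for
$\Gamma_0(d)$. Write their eigenvalues as $1/4-\vartheta_i^2$ with
$\vartheta_i>0$, and let $\rho_i(h)$ be the coefficient of
$\sqrt y\,K_{\vartheta_i}(2\pi hy)\e(hx)$. Kuznetsov's formula, the spectral
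large sieve and the bounds for the Bessel transforms
\cite[Theorems 1 and 2, Lemma 7.1]{DI} show that the inner sum is
\[
\ll X^{1/2+o(1)}\Bigl(1+\frac hd+\sum_i|\rho_i(h)|^2(X/h)^{2\vartheta_i}\Bigr).
\]
For $1\le Y\le X$ we have the density estimate \cite[\S16.5]{IK}
\[
\sum_i|\rho_i(h)|^2Y^{2\vartheta_i}
\ll X^{o(1)}\Bigl(1+\frac{(h,d)^{1/2}(hY)^{1/2}}d\Bigr).
\]
Take $Y=\max(1,d^2/h)\le X/h$. Since $\vartheta_i\le7/64<1/8$ by
Kim and Sarnak \cite{Kim}, we have
$(X/h)^{2\vartheta_i}\le Y^{2\vartheta_i}(X/(hY))^{1/4}$.
The sum over $i$ in the first display is therefore
$O(X^{1/4+o(1)}(h,d)^{1/2}(h+d^2)^{1/4}/d)$. Summation over $d$ proves the lemma.
\end{proof}

\section{Passing to prime moduli}\label{sec:primes}
We now prove Theorem~\ref{th:main}. The primes dividing $h$ contribute
$O(H)$ to the inner sum in \eqref{eq:main}. As $|V_p|\le2$, it suffices to
prove that
\begin{equation}\label{eq:smooth}
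\sum_{h\le H}\Bigl|\sum_pV_p(h)g(p/X)\Bigr|=o\Bigl(\frac{HX}{\log X}\Bigr)
\end{equation}
for each fixed smooth $g$ with compact support in $(0,1)$.
Fix $\eta>0$, sufficiently small in terms of $\varepsilon$, and put
\[
\kappa=\eta^{9/10},\qquad\lambda=\eta^{4/5},\qquad D=X^{1/2-3\kappa}.
\]
Call a contribution to \eqref{eq:smooth} acceptable if, for large $X$, it is
$O(\eta^{1/10}HX/\log X)$ with a constant independent of $\eta$.

Let $0\le\psi\le1$ be smooth, equal to one on $[-1,1]$, and supported in
$(-2,2)$. With $\mu$ the M\"obius function, put
\[
\Psi(n)=\sum_{\substack{d\mid n\\ d\ \eta\text{-rough}}}\mu(d)\psi(d/D),\qquad
\Theta(n)=\sum_{\substack{e\mid n\\ p\mid e\Rightarrow p\le X^\eta}}
\mu(e)\psi\Bigl(\frac{\log e}{\kappa\log X}\Bigr).
\]
The product $\Psi\Theta$ is a sum over divisors up to $2X^{1/2-\kappa}$ with
coefficients bounded by one. Lemma~\ref{lem:spectral} gives
\begin{equation}\label{eq:sieved}
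\sum_n\Psi(n)\Theta(n)\frac{S(h,h;n)}{\sqrt n}\,g(n/X)
\ll X^{1-\min(\kappa,\varepsilon)/3}\qquad(h\le H).
\end{equation}

We first remove the $n$ that are not $\eta$-rough. For such $n$ we have
$\Theta(n)=0$ unless more than $\kappa/\eta$ primes up to $X^\eta$ divide
$n$. Fourier inversion of $\psi$ therefore gives
\[
|\Theta(n)|\le2^{-\kappa/\eta}\int|\widehat\psi(u)|
\prod_{\substack{p\mid n\\p\le X^\eta}}
2\min\Bigl(2,\frac{2\pi|u|\log p}{\kappa\log X}\Bigr)\,du.
\]
By Weil's bound, the average of $|S(h,h;n)|/\sqrt n$ over $h\le H$ is at most
$\tau(n)\sum_{e\mid n}e^{-1/2}$. Also $|\Psi(n)|$ is at most
$\prod_{p\mid n,\,p>X^\eta}2$. For multiplicative $f$ with
$0\le f(p^a)\ll a$ one has \cite[Ch.~0]{HT}
\[
\sum_{n\le X}f(n)\ll\frac X{\log X}\exp\Bigl(\sum_{p\le X}\frac{f(p)}p\Bigr).
\]
Apply this for each $u$. The primes up to $X^\eta$ give a factor
$(2+|u|)^{O(1)}$, and the others give $O(\eta^{-4})$. The total is
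$O(2^{-\kappa/\eta}\eta^{-4}HX/\log X)$, which is acceptable.

On $\eta$-rough integers $\Theta=1$. Those that are not squarefree, or not
coprime to $h$, contribute $O_\eta(HX^{1-\eta/2})$ in all. Primes in the
support of $g(n/X)$ have $\Psi(n)=1$. By \eqref{eq:sieved}, up to an acceptable error
the prime sum in \eqref{eq:smooth} is the negative of
\begin{equation}\label{eq:composite}
\sum_{2\le k\le1/\eta}\frac1{k!}\sum_{p_1,\dots,p_k>X^\eta}
\Psi(n)V_n(h)g(n/X),\qquad n=p_1\cdots p_k.
\end{equation}

Split \eqref{eq:composite} into dyadic boxes $p_i\sim X^{t_i}$, and label
each box so that $t_1\ge\dots\ge t_k$. Then $\sum t_i=1+O_\eta(1/\log X)$.
We may assume $t_1\le1/2+3\kappa$, since otherwise $1<n/p_1<D$ and $\Psi(n)=0$.
We discard three kinds of boxes, using $|\Psi(n)V_n(h)|\le4^k$.

Those with $k=2$ contribute $O(\kappa X/\log X)$ for each $h$.
Next consider those with $t_1>1/2-\lambda$ and $t_3>1/4-\lambda$.
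Here $p_2,p_3$ lie between $X^{1/4-\lambda}$ and $X^{1/4+2\lambda}$, and
$p_4\cdots p_k\le X^{3\lambda}$. Summing first over $p_1$ bounds their
contribution by
\[
\frac X{\log X}\,O\bigl(\lambda^2(\lambda/\eta)^4\bigr)
=O\Bigl(\frac{\eta^{4/5}X}{\log X}\Bigr).
\]
Lastly, consider the boxes for which $|\sum e_it_i|\le2\delta$ for some
nonzero $(e_i)\in\{0,\pm1\}^k$. For large $X$ there are
$O_\eta(\delta(\log X)^{k-1})$ of them, each contributing
$O_\eta(X/(\log X)^k)$. We fix $0<\delta<\eta/2$ so small that this too is acceptable.

By the upper bound sieve, all but $O(\eta^{1/10}H)$ of the integers
$h\le H$ exceed $\eta H$ and have prime factors
\[
s\in(X^\eta,X^\kappa],\qquad j\in(X^{7\kappa},X^\lambda],\qquad
l\in(X^{6\lambda},X^{\sqrt\eta}].
\]
For the exceptional $h$ the trivial bound on the prime sum is acceptable.
Write each of the others as $h=mjls$, and place the four factors in dyadic
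ranges, with $m\sim X^\theta$. Since $\eta$ is small, $\theta\ge1/15$.

On each box, $\Psi(n)g(n/X)$ agrees at squarefree $n$ with a smooth function of
the variables $p_i/X^{t_i}$ whose derivatives are $O_\eta(1)$. A Fourier
expansion separates the variables. We shall group the primes into three factors
$b,x,y$ and apply Proposition~\ref{prop:three}. Each product of variables has
$O_\eta(1)$ representations and lies in one of $O_\eta(1)$ dyadic ranges.

Suppose first that $t_3\le(1+\theta)/4+\lambda$. Take $b=p_3$ and $t=ml$, and
give $j,s$ their roles in the proposition. Start with the groups
$\{p_1\}$ and $\{p_2\}$. Add $p_4,\dots,p_k$ one at a time to the group
whose exponents have the smaller sum. Let $y$ be the product of the larger
group at the end, and $x$ that of the smaller. Either $y=p_1$, in which case
$N/M\asymp BX^{2t_1-1}$, or $N/M\ll X^{t_4}\le B$.

If $t_3\le1/4-\lambda$, then $N/M\ll BX^{6\kappa}$, $J\gg X^{7\kappa}$ and
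$B^4J\le X^{1-3\lambda}$. So case (b) applies.
If $t_3>1/4-\lambda$, then $t_1\le1/2-\lambda$, and so $N/M\ll B$.
As the third kind of box was discarded, it follows that
$X^\delta\le N/M\le BX^{-\delta}$. Moreover $J\le B\le X^{1/3}$,
\[
B^4J\le X^{1+\theta+5\lambda},\qquad T\gg X^{\theta+6\lambda}.
\]
So case (c) applies.

Suppose now that $t_3>(1+\theta)/4+\lambda$. The factors $p_1$, $p_2$ and
$p_3\cdots p_k$ have exponents which, in decreasing order, satisfy
$u_1\ge u_2\ge u_3>(1+\theta)/4+\lambda$. Their sum is $1+o(1)$, so
$2u_1+\theta\le1-4\lambda+o(1)$. Since
$(u_1-u_2)+2(u_2-u_3)=1-3u_3+o(1)$, we also have
\[
\min(u_1-u_2,\,u_2-u_3)\le\frac1{12}-\frac\theta4-\lambda+o(1)
\le\theta-\lambda+o(1).
\]
The last inequality is where $\theta\ge1/15$ is needed. Take for $x,y$ the two
factors giving this minimum, and for $b$ the third. Case (a) applies with
$m$ in the role of $j$ and with $t=jl$.

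Thus every remaining box, with each choice of dyadic ranges for $m,j,l,s$,
contributes $O_\eta(HX^{1-c})$ for some $c=c(\eta)>0$. There are
$(\log X)^{O_\eta(1)}$ such choices. The left side of \eqref{eq:smooth} is
therefore $O(\eta^{1/10}HX/\log X)$ for large $X$. Letting $\eta\to0$
proves \eqref{eq:smooth}, and with it Theorem~\ref{th:main}.

\end{document}
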